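\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dual}[2]{\langle #1,#2\rangle}
\newcommand{\du}{\,\mathrm{d}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Collision of vortices with a boundary]{Collision of shallow water vortices and vortex rings with a boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
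We determine the motion of a concentrated vortex of the lake equations whose isobath meets the shore. A vortex with a radial core of size $\eps$, starting at depth $b_0$, reaches the shore, glides along it through deeper water at a distance comparable to $\eps^{1-b_0/b}$, and leaves it with its core intact where the depth $b$ returns to $b_0$. As $\eps\to0$ the trajectory becomes discontinuous: it obeys Richardson's law inside the lake and jumps across arcs of the shore. No symmetry of the lake and no bound on the ratio of the depths is needed. We also construct smooth vortex rings of the three-dimensional Euler equation that jump over a ball or spread along a wall according to the same law.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Statement of the problem}
At vanishing Froude number, the horizontal velocity $\mathbf u$ and the surface height $h$ of an ideal fluid in a basin $\Omega\subset\R^2$ of depth $b$ obey the lake equations \cite{CHL}
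\[
\left\{
\begin{aligned}
 \dive(b\mathbf u)&=0&&\text{in }\Omega,\\
 \partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u&=-\nabla h&&\text{in }\Omega,\\
 \mathbf u\cdot\mathbf n&=0&&\text{on }\partial\Omega.
\end{aligned}
\right.
\]
The flow preserves the measure $\mu=b\du x$ and transports the \emph{potential vorticity} $\xi=(\curl\mathbf u)/b$. If $\Omega$ is simply connected, the equations become, with $\nabla^\perp=(\partial_2,-\partial_1)$,
\begin{equation}\label{eqLake}
 \partial_t\xi+\frac{\nabla^\perp\psi}{b}\cdot\nabla\xi=0,\qquad
 -\dive\Bigl(\frac{\nabla\psi}{b}\Bigr)=b\,\xi,\qquad \psi|_{\partial\Omega}=0 .
\end{equation}
For $(x_1,x_2)=(z,r)$ and $b=r$, this is the axisymmetric Euler equation without swirl.

A vortex of unit circulation with a core of size $\eps$ is expected to follow an isobath, with the velocity
\begin{equation}\label{eqRichardson}
 \frac{\log\frac1\eps}{4\pi}\,\nabla^\perp\log b .
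\end{equation}
For $b=r$ this is the leading term of Kelvin's formula for a vortex ring. For lakes it was derived formally by Richardson \cite{Ri}. De Valeriola and Van Schaftingen \cite{dVVS} constructed steady vortices that agree with \eqref{eqRichardson}. They also found steady vortices that converge to the boundary and violate it, and they suggested an interaction with the boundary as the explanation. For the evolution problem, \eqref{eqRichardson} was proved for rings in the whole space \cite{BCM,BuCM,GJZ}, for one vortex in a lake by Dekeyser and Van Schaftingen \cite{DVS}, and for several vortices by Hientzsch, Lacave and Miot \cite{HLM}.

In these dynamical results the isobath of the vortex does not meet the boundary. When it does, \eqref{eqRichardson} drives the vortex into the shore in finite time and predicts nothing afterwards. This happens in particular to a ring aimed at an obstacle, a situation that Helmholtz described for a plane wall \cite{He} and Dyson studied formally \cite{Dy}. (Colliding rings also appear in connection with the growth of the vorticity \cite{Coll}.)

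A formal answer is given by the conservation of energy. A vortex at distance $d$ from the shore has energy $\frac{b}{4\pi}\log\frac d\eps+O(1)$. It can thus move from the depth $b_0$ to a depth $b>b_0$ by approaching the shore to the distance $\eps^{1-b_0/b}$, where its image carries it at a speed of order $1/d$.

The difficulty is that the same energy could be absorbed by a spreading of the core, and a general lake has no second conservation law to exclude this. The core is exposed to a strain of order $d^{-2}$ during a time of order $d$. A Gr\"onwall argument based on the strain therefore loses a factor $e^{C/d}$, where $d$ is a power of $\eps$ whose exponent can be arbitrarily close to $1$. For comparison, the distance between the leapfrogging rings of \cite{DDMW,GHH} is a negative power of $\log\frac1\eps$.

\subsection{Vortices for the shallow water equation}
Let $\Omega$ be bounded, smooth and simply connected, and let $b\in C^\infty(\bar\Omega)$ be positive. We fix $x_0\in\Omega$ and assume that $b_0=b(x_0)$ is a regular value of $b$ on $\bar\Omega$ and of $b|_{\partial\Omega}$. The boundary of $\{x\in\Omega: b(x)>b_0\}$ is then a finite disjoint union of Jordan curves. Let $\Gamma$ be the one through $x_0$. It consists of \emph{isobath arcs} and \emph{shore arcs}, which meet transversally.

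We define the limiting motion $q:[0,\infty)\to\Gamma$ as follows. It starts at $q(0)=x_0$ and solves $\dot q=\nabla^\perp\log b(q)$ on the isobath arcs. Whenever it reaches an end of a shore arc, it \emph{jumps} to the other end of this arc and continues from there. This motion is periodic.

The core of the vortex is described by a radial nonincreasing function $\xi_*\in C^\infty(\R^2)$, supported in the closed unit disc, with $\int\xi_*=1$. Let $\xi_\eps^\circ$ be the radial nonincreasing function centred at $x_0$ such that
\[
 \mu(\{\xi^\circ_\eps>\lambda\})=\eps^2\abs{\{\xi_*>\eps^2\lambda\}}\qquad\text{for every }\lambda>0 .
\]
It is smooth and has circulation $\int\xi_\eps^\circ\du\mu=1$. Other circulations are obtained by rescaling time. Smooth data give global smooth solutions of \eqref{eqLake} \cite{Ol}.

We write $L=\log\frac1\eps$. We denote by $d$ a smooth function on $\bar\Omega$ comparable to $\dist(\cdot,\partial\Omega)$; the statement does not depend on its choice.

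\begin{theorem}\label{thmLake}
Let $\xi_\eps$ be the solution of \eqref{eqLake} with initial datum $\xi^\circ_\eps$, or with any smooth $\mu$-rearrangement of $\xi_\eps^\circ$ within distance $\eps^2$ of it in $L^1(\mu)$. There exist $t_0,\gamma,C>0$ and, for small $\eps$, curves $X_\eps\in C^1([0,t_0];\Omega)$ such that, for $t\in[0,t_0]$ and $X=X_\eps(t)$:
\begin{enumerate}[\upshape(a)]
\item the core keeps its shape,
\[
 \int_\Omega\Bigl\lvert\xi_\eps(t,x)-\frac1{\eps^2}\xi_*\Bigl(\frac{\sqrt{b(X)}\,(x-X)}{\eps}\Bigr)\Bigr\rvert\du\mu\le\eps^\gamma,
 \qquad\int_{\Omega\setminus B(X,C\eps)}\xi_\eps(t)\du\mu\le\eps^{3/2};
\]
\item the distance to the shore is determined by the depth,
\[
 C^{-1}\eps^{1-b_0/b(X)}\le d(X)\le C\eps^{1-b_0/b(X)};
\]
\item the speed $\abs{\dot X}$ is comparable to $L+1/d(X)$ and, uniformly in $t$,
\[
 \dot X=\frac1{4\pi}\Bigl(\log\frac{d}{\eps}\,\nabla^\perp\log b+\nabla^\perp\log d\Bigr)(X)+o\Bigl(L+\frac1{d(X)}\Bigr).
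\]
\end{enumerate}
Moreover, for every $\tau\ge0$ at which $q$ is continuous,
\[
 \lim_{\eps\to0}X_\eps\Bigl(\frac{4\pi\tau}{L}\Bigr)=q(\tau).
\]
\end{theorem}

The interval $[0,t_0]$ contains a number of revolutions around $\Gamma$ of the order of $\log\frac1\eps$. The second term in (c) is the dynamical counterpart of the boundary interaction suggested in \cite{dVVS}. To our knowledge, theorem~\ref{thmLake} is the first result that continues Richardson's law past a collision with the shore. Its hypothesis on the core is stronger than those of \cite{DVS,HLM}, and we do not know whether it holds for arbitrary concentrated data.

\subsection{Vortex rings for the Euler equation}
By a \emph{ring with centre $X_\eps=(z_\eps,r_\eps)$} we mean a smooth axisymmetric solution without swirl of the Euler equation, with finite energy and tangent to the boundary, whose azimuthal vorticity is nonnegative, has circulation $1$, and is supported at time $t$ in the disc $B(X_\eps(t),C\eps)$ of the meridian plane. We first consider the exterior of a ball, in which steady rings were constructed in \cite{dVVS}.

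\begin{theorem}\label{thmBall}
Let $r_0\in(0,1)$, $a_0=\sqrt{1-r_0^2}$, $z_0<-a_0$ and $\tau_1>\tau_*=r_0(-z_0-a_0)$. For small $\eps$ there exists a ring outside the unit ball of $\R^3$, defined for $0\le t\le4\pi\tau_1/L$, whose centre is at a distance comparable to $\eps^{1-r_0/r_\eps}$ from the ball and satisfies
\[
 \lim_{\eps\to0}X_\eps\Bigl(\frac{4\pi\tau}L\Bigr)=
 \begin{cases}(z_0+\tau/r_0,\;r_0)&\text{if }0\le\tau<\tau_*,\\
 (z_0+2a_0+\tau/r_0,\;r_0)&\text{if }\tau_*<\tau\le\tau_1.\end{cases}
\]
It passes over the equator with a speed comparable to $\eps^{r_0-1}$.
\end{theorem}

However small $r_0$ is, the ring thus stretches around the ball and reappears behind it with its initial radius, in a time that is negligible on the scale of its free motion. We have a similar result for Helmholtz's wall or, after reflection, for the head-on collision of two rings.

\begin{theorem}\label{thmWall}
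Let $0<r_0<r_1$ and $z_0<0$. For small $\eps$ there exists a ring in $\{z<0\}$, defined on an interval $[0,t_\eps]$, such that $X_\eps(0)=(z_0,r_0)$, $r_\eps(t_\eps)=r_1$, $\abs{z_\eps}$ is comparable to $\eps^{1-r_0/r_\eps}$, and $Lt_\eps/4\pi\to r_0\abs{z_0}$ as $\eps\to0$.
\end{theorem}

The proofs combine an accurate approximate solution with an energy functional in the manner of Arnold \cite{Ar}. This strategy was used for rings by D\'avila, del Pino, Musso and Wei \cite{DDMW} and by Gallay and \v Sver\'ak \cite{GS}. The coercivity of the functional comes from a device of Yan and Yao \cite{YY}.

Two further points allow us to reach the shore. First, the approximate cores, seen from their centre, change at a rate given by the \emph{speed} $1/d$ rather than by the strain $1/d^2$. Second, we truncate the functional along the streamlines of the moving frame, so that the vorticity left behind contributes only cubic terms at the rate of the strain. The functional then grows at most exponentially in the \emph{distance travelled}.

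In section~\ref{secApprox} we construct the approximate solutions, and in section~\ref{secStab} we prove their stability. The theorems are deduced in section~\ref{secVortices}.

\section{Construction of approximate solutions}\label{secApprox}

\subsection{Preliminaries}
We write $k\times p=k_1p_2-k_2p_1$ and $\{f,g\}=b^{-1}\nabla^\perp f\cdot\nabla g$. We set $\dual fg=\int_\Omega fg\du\mu$ and $\norm f_1=\int_\Omega\abs f\du\mu$. Let $G$ be the Dirichlet Green function of $-\dive(b^{-1}\nabla\,\cdot\,)$, and let $Gf(x)=\dual{G(x,\cdot)}{f}$. Then \eqref{eqLake} reads $\partial_t\xi+\{G\xi,\xi\}=0$, and the energy $E=\frac12\dual\xi{G\xi}$ is conserved.

If $Z$ is a Lipschitz vector field tangent to $\partial\Omega$, $f$ is bounded and $u=Gf$, two integrations by parts give
\begin{equation}\label{eqRellich}
 \mathcal B_Z(f):=\dual{Z\cdot\nabla u}{f}=\int_\Omega\frac{\nabla u\cdot DZ\,\nabla u}{b}-\frac{\abs{\nabla u}^2}{2}\dive\frac Zb .
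\end{equation}

Let $\varphi$ be a conformal map of $\Omega$ onto the unit disc. It extends to a smooth diffeomorphism of the closures. From now on,
\[
 d=1-\abs\varphi^2,\qquad T=\nabla^\perp d,\qquad N(y)=\tfrac1{2\pi}\log\tfrac1{\abs y}.
\]

\begin{lemma}\label{lemGreen}
One has $0\le G(x,x')\le C(1+\abs{\log\abs{x-x'}})$, $\abs{\nabla_xG(x,x')}\le C/\abs{x-x'}$ and
\[
 G(x,x')=A(x,x')\log\frac1{\abs{x-x'}}+R(x,x'),
\]
where $A\in C^\infty(\bar\Omega\times\bar\Omega)$ and $A(x,x)=b(x)/2\pi$. The function $R(X,X)-\frac{b(X)}{2\pi}\log d(X)$ and its gradient are bounded. There exists $c_0>0$ such that $\tilde R(X,p,p')=R(X+p,X+p')$ satisfies, for $\abs p,\abs{p'}\le c_0d(X)$ and every multi-index $\alpha$,
\begin{equation}\label{eqR}
 \abs{\partial^\alpha\tilde R}+\abs{\partial^\alpha(T(X)\cdot\nabla_X\tilde R)}\le C_\alpha(1+\abs{\log d})\,d^{-\abs\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
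We have $G=\sqrt{b(x)b(x')}\,g$, where $g$ is the Green function of $-\Delta+Q$ and $Q=b^{1/2}\Delta b^{-1/2}$. Extend $b$ to a smooth bounded domain containing $\bar\Omega$, and let $\tilde g$ be the corresponding Green function. Hadamard's construction \cite[\S17.4]{Ho}, with Borel summation of its series, gives $\tilde g=\tilde A\log\frac1{\abs{x-x'}}+\tilde B$. Here $\tilde A$ and $\tilde B$ are smooth on $\bar\Omega\times\bar\Omega$ and $\tilde A=\frac1{2\pi}+O(\abs{x-x'}^2)$. By the maximum principle, $0\le g\le\tilde g$.

The Green function of $-\Delta$ is $g_0=N(x-x')+s_0$, where
\[
 2\pi s_0=\log\bigl\lvert1-\varphi(x)\overline{\varphi(x')}\bigr\rvert-\log\Bigl\lvert\frac{\varphi(x)-\varphi(x')}{x-x'}\Bigr\rvert,
\]
and $\abs{\nabla g_0}\le C/\abs{x-x'}$. Since $g-g_0=-\int g_0(x,\cdot)\,Q\,g(\cdot,x')$, this difference has a bounded gradient in $x$ and, by symmetry, in $x'$. This proves the first two bounds. It also shows that $s_1=g-\tilde g-s_0$ and its gradient are bounded. Since
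\[
 \bigl(-\Delta_x-\Delta_{x'}+Q(x)+Q(x')\bigr)s_1=-\bigl(Q(x)+Q(x')\bigr)s_0,
\]
interior estimates on balls of radius comparable to $d$ give $\abs{\partial^\alpha s_1}\le C_\alpha d^{1-\abs\alpha}$ for $\abs\alpha\ge1$ in the region considered. The same holds for $\tilde B$ and for the second logarithm in $s_0$.

As $R=\sqrt{b(x)b(x')}(\tilde B+s_0+s_1)$, only the first logarithm remains to be studied. The function $n=1-\varphi(X+p)\overline{\varphi(X+p')}$ is smooth and equals $d(X)$ when $p=p'=0$. Hence $\abs n$ is comparable to $d$ if $c_0$ is small, and $T\cdot\nabla_Xn=O(d)$. The conclusion follows.
\end{proof}

We fix $0<\eta<b_0/\max b$. The centre $X$ of the vortex will range in $\mathcal U=\{d>\eps^{1-\eta}\}$, on which we set
\[
 \delta=\frac\eps d<\eps^\eta,\qquad W=L+\frac1d,\qquad\eps_X=\frac{\eps}{\sqrt{b(X)}} .
\]
We write $f\preceq m$ if $\abs f\le CL^Cm$ for some $C$ independent of $\eps$ and $X$. In particular $W\preceq1/d$, and $f\preceq\delta$ implies $f=o(1)$.

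Let $m=\eps^jd^k$, and let $f$ depend on $X\in\mathcal U$ and possibly on a point $y$ of a fixed disc. We write
\begin{align*}
 f&=O_\infty(m)&&\text{if }\partial_X^\alpha\partial_y^\beta f\preceq m\,d^{-\abs\alpha}\text{ for all }\alpha,\beta,\\
 f&=O_T(m)&&\text{if both $f$ and $T\cdot\nabla_Xf$ are }O_\infty(m).
\end{align*}
Since $T\cdot\nabla d=0$, one has $m=O_T(m)$. In both classes the weights multiply under products, and a derivative in $X$ divides the weight by $d$.

\subsection{The linearized operator}
Let $B_s$ be the disc of radius $s$ centred at $0$, and let $\psi_*=N*\xi_*$. The radial functions $a=-\psi_*'/\abs y>0$ and $g=-\xi_*'/\abs y\ge0$ are smooth. When the core is displaced along $\nabla^\perp S$, the variation of the stream function at the displaced point is
\[
 \mathcal AS=\nabla^\perp S\cdot\nabla\psi_*-N*(\nabla^\perp S\cdot\nabla\xi_*)=-a\,\partial_\theta S+N*(g\,\partial_\theta S).
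\]
We denote by $\Pi$ the operator that subtracts from a function its mean on each circle centred at $0$.

\begin{lemma}\label{lemLinear}
There is a continuous linear map $F\mapsto(S,U)$ from $\Pi C^\infty(\bar B_4)$ to $C_c^\infty(B_5)\times\R^2$ such that $\mathcal AS-U\times y=F$ on $B_4$.
\end{lemma}

\begin{proof}
The operator $\mathcal A_0\sigma=a\sigma-N*(g\sigma)$ is Fredholm of index $0$ on every space $\Pi C^{k,1/2}(\bar B_4)$. If $\mathcal A_0\sigma=0$, then $\phi=N*(g\sigma)$ decays at infinity and solves $-\Delta\phi=(g/a)\phi$ in $\R^2$. So does $\partial_j\psi_*=-ay_j$. Writing the $m$-th angular mode of $\phi$ as $sa(s)f(s)e^{im\theta}$, where $s=\abs y$ and $m\ne0$, we obtain
\[
 \int_0^\infty s^3a^2\Bigl(\abs{f'}^2+\frac{m^2-1}{s^2}\abs f^2\Bigr)\du s=0 .
\]
The kernel is therefore spanned by $y_1$ and $y_2$. By symmetry, the range is orthogonal to $gy_1$ and $gy_2$. Since $\int gy_j^2>0$, the functions $y_1,y_2$ span a complement of the range.

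We can thus solve $-\mathcal A_0\sigma-U\times y=F$ uniquely with $\int g\sigma y=0$. We then solve $\partial_\theta S=\sigma$ with $\Pi S=S$, and extend $S$ by a continuous linear extension operator.
\end{proof}

\subsection{An almost invariant family of cores}
Let $\Lambda_X:B_5\to\Omega$ be a family of embeddings that pull $\mu$ back to $\eps^2\du y$. We define
\[
 \xi_X=\eps^{-2}\xi_*\circ\Lambda_X^{-1},\qquad\psi_X=G\xi_X,\qquad H(X)=\tfrac12\dual{\xi_X}{\psi_X},
\]
and $\hat f=f\circ\Lambda_X$. The field $\partial_{X_i}\Lambda_X\circ\Lambda_X^{-1}$ preserves $\mu$. It is thus of the form $b^{-1}\nabla^\perp\chi_i$, where
\begin{equation}\label{eqChi}
 \nabla_y\hat\chi_i=\hat b\;\partial_{X_i}\Lambda_X\times\nabla_y\Lambda_X,\qquad\partial_{X_i}\xi_X=-\{\chi_i,\xi_X\}.
\end{equation}

\begin{proposition}\label{propFamily}
For small $\eps$ there exist such a family and a vector field $V=O_T(1/d)$ on $\mathcal U$ such that
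\begin{align}
 \Lambda_X(y)&=X+\eps_X\bigl(y+O_T(\delta)\bigr),\label{eqLambda}\\
 \hat\psi_X&=c_X+b(X)\psi_*+O_T(\delta),\qquad c_X=\tfrac{b(X)}{2\pi}\log\tfrac1{\eps_X}+R(X,X),\label{eqPsiHat}
\end{align}
and such that, with $\chi=\sum_iV_i\chi_i$, the function $\hat\varrho=\Pi(\hat\psi_X-\hat\chi)$ is $O_T(\eps^{40})$ on $B_4$.
\end{proposition}

In particular, the family is almost invariant under the flow:
\begin{equation}\label{eqApprox}
 V\cdot\nabla_X\xi_X+\{\psi_X,\xi_X\}=\{\varrho,\xi_X\}=O(\eps^{30}).
\end{equation}

\begin{proof}[Proof of proposition~\ref{propFamily}]
Define $\Lambda^0_X(y)=X+\eps_X(\lambda,y_2)$, where $\lambda=y_1+O_T(\eps)$ is determined by
\[
 \int_0^\lambda b\bigl(X+\eps_X(s,y_2)\bigr)\du s=b(X)y_1 .
\]
This map pulls $\mu$ back to $\eps^2\du y$. For $S=O_T(\delta)$ supported in $B_5$, let $\Lambda_X$ be the composition of $\Lambda_X^0$ with the time-one flow of $\nabla_y^\perp S$. Then \eqref{eqLambda} holds. By \eqref{eqChi}, up to a constant,
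\begin{equation}\label{eqChiHat}
 \hat\chi_i=\eps\sqrt{b(X)}\bigl(\mathbf e_i\times y+O_T(\delta)\bigr).
\end{equation}

In the integral $\hat\psi_X(y)=\int G(\Lambda_X(y),\Lambda_X(y'))\xi_*(y')\du y'$ we put $y'=y+se^{i\beta}$. Then $\abs{\Lambda_X(y)-\Lambda_X(y')}=\eps_Xs\abs{Me^{i\beta}}$, where $M=\mathrm{Id}+O_T(\delta)$ is the mean of $D\Lambda_X/\eps_X$ on the segment $[y,y']$. The only singular factor is $\log s$. It does not depend on $X$, $y$ or $S$, so we can differentiate under the integral sign. By lemma~\ref{lemGreen} and the mean value formula,
\[
 A(\Lambda_X(y),\Lambda_X(y'))=\tfrac{b(X)}{2\pi}+O_T(\eps),\qquad R(\Lambda_X(y),\Lambda_X(y'))=R(X,X)+O_T(\delta).
\]
This proves \eqref{eqPsiHat}.

For $S,U=O_T(\delta)$, consider on $B_4$
\[
 F(S,U)=\Pi\Bigl(\hat\psi_X-\eps^{-1}\sum_iU_i\hat\chi_i\Bigr).
\]
We have $F(0,0)=O_T(\delta)$. We claim that if $S',U'=O_T(\delta^k)$ with $k\ge1$, then
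\[
 F(S+S',U+U')=F(S,U)+b(X)\mathcal AS'-\sqrt{b(X)}\,U'\times y+O_T(\delta^{k+1}).
\]
Indeed, the term $\log\abs{Me^{i\beta}}$ yields $b(X)\mathcal AS'$, with an error that contains an additional factor $S$, $S'$ or $\eps$. The variation of $\Lambda_X$ is $O_T(\eps\delta^k)$, so the variations of $A$ and $R$ are $O_T(\delta^{k+1})$. By \eqref{eqChi}, the variation of $\eps^{-1}\hat\chi_i$ is $O_T(\delta^k)$, and it is multiplied by $U+U'=O_T(\delta)$. The term in $U'$ comes from \eqref{eqChiHat}.

By lemma~\ref{lemLinear}, an error $F=O_T(\delta^k)$ can thus be improved to $O_T(\delta^{k+1})$. We stop when $k\eta\ge40$ and set $V=U/\eps$.
\end{proof}

The field $V$ is large, but it is almost parallel to the shore. We deduce this from the Hamiltonian structure.

\begin{lemma}\label{lemVelocity}
Uniformly on $\mathcal U$,
\begin{equation}\label{eqHV}
 H=\frac b{4\pi}\log\frac d\eps+O(1),\qquad V=\frac1{4\pi}\Bigl(\log\frac d\eps\,\frac{\nabla^\perp b}b+\frac Td\Bigr)+o(W).
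\end{equation}
Moreover $V=\alpha T+O_\infty(1)$, where $\alpha=O_\infty(1/d)$ and $\abs\alpha\le CW$. Consequently,
\begin{equation}\label{eqSlow}
 f=O_T(m)\quad\Longrightarrow\quad V\cdot\nabla_Xf=O_\infty(m/d).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eqPsiHat} and lemma~\ref{lemGreen}, $H=O_T(1)$. More precisely, $H$ is the sum of $\frac b{4\pi}\log\frac d\eps$, of a bounded function with bounded gradient, and of a term $O_T(\delta)$. Next,
\[
 \partial_iH=\dual{\{\chi_i,\psi_X\}}{\xi_X}=\eps^{-2}\int\nabla^\perp\hat\chi_i\cdot\nabla\hat\psi_X\;\xi_*\du y .
\]
The radial part of $\hat\psi_X-\hat\chi$ does not contribute to this integral, and the matrix $\int\nabla^\perp\hat\chi_i\cdot\nabla\hat\chi_j\,\xi_*$ is antisymmetric. By \eqref{eqChiHat},
\[
 V=\bigl(b+O_T(\delta)\bigr)^{-1}\nabla^\perp H+O_T(\eps^{39}).
\]
This gives \eqref{eqHV}. Since $\nabla^\perp H\cdot\nabla d=-T\cdot\nabla H$, it also gives $V\cdot\nabla d=O_\infty(1)$. We take $\alpha=V\cdot T/\abs T^2$ near $\partial\Omega$, cut off at a fixed distance from $\partial\Omega$.
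\end{proof}

\subsection{The moving frame}
Let $\Phi^0(x)=b(X)V\times(x-X)$, and choose the constant in $\chi$ so that $\chi=\Phi^0$ at $\Lambda_X(0)$. Let $\zeta$ be such that $\hat\zeta\in C_c^\infty(B_4)$ is a fixed function equal to $1$ on $B_3$. On $B(X,c_0d)$ we define
\[
 \Phi=\Phi^0+\zeta\,(\chi+\varrho-\Phi^0),\qquad Y=b^{-1}\nabla^\perp\Phi,\qquad\Psi=\psi_X-\Phi-\tilde c_X,
\]
where the constant $\tilde c_X$ is chosen so that $\hat\Psi(0)=0$. Thus $Y$ is the velocity of a frame that carries the core, and $\Psi$ is the stream function in this frame.

\begin{lemma}\label{lemFrame}
\begin{enumerate}[\upshape(a)]
\item On $B_3$, $\hat\Psi$ is radial, $\hat\Psi=b(X)(\psi_*-\psi_*(0))+O_T(\delta)$ and $\hat Y=V\cdot\nabla_X\Lambda_X+O(\eps^{30})$.
\item One has $\abs Y+\abs{DY}\le CW$ and $\abs{Y-V}\le CW(\abs{x-X}+\eps)$.
\item If $2\eps_X\le\abs p\le c_0d$, then
\begin{gather*}
 \Psi(X+p)=b(X)\bigl(\psi_*(p/\eps_X)-\psi_*(0)\bigr)+\Psi^1(X,p),\\
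 \abs{\Psi^1}+\abs p\abs{\nabla_p\Psi^1}+d\,\abs{V\cdot\nabla_X\Psi^1}\preceq\abs p/d .
\end{gather*}
\item There exist a vector $\beta_0\preceq1/d$ and a matrix $\beta_1\preceq1/d^2$, depending only on $X$, such that $\nabla_X(\psi_X-\Psi)(x)-\beta_0-\beta_1(x-X)\preceq\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eqChi},
\[
 \nabla_y(\hat\chi-\hat\Phi^0)=\bigl(\hat b\,V\cdot\nabla_X\Lambda_X-b(X)V\bigr)\times\nabla_y\Lambda_X .
\]
By \eqref{eqLambda} and \eqref{eqSlow},
\[
 V\cdot\nabla_X\Lambda_X=V+(V\cdot\nabla\eps_X)\,y+O_\infty(\eps\delta/d).
\]
Hence $\hat\chi-\hat\Phi^0$ is $O_\infty(\eps^2/d)$, and its norm in $C^2(B_4)$ is at most $C\eps^2W$. This gives (b). Together with proposition~\ref{propFamily}, it gives (a) and $\tilde c_X=c_X+b(X)\psi_*(0)+O_T(\delta)$.

For (d), note that $\nabla_X(\Phi^0+\tilde c_X)$ is affine in $x$, with coefficients of the stated size. The derivative of $\Phi-\Phi^0$ with respect to $X$, at fixed $x$, is $\preceq\eps^{-1}\eps^2/d=\delta$.

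In (c), the point $X+p$ is at distance at least $c\abs p$ from $\Lambda_X(B_1)$. The function $\Psi^1$ is the sum of $-\Phi$, of a term $O_T(\delta)$ independent of $p$, and of the integrals against $\xi_*(y)$ of
\begin{gather*}
 \Bigl(A(X+p,\Lambda_X(y))-\frac{b(X)}{2\pi}\Bigr)\log\frac1{\abs{X+p-\Lambda_X(y)}},\qquad
 \frac{b(X)}{2\pi}\log\frac{\abs{p-\eps_Xy}}{\abs{X+p-\Lambda_X(y)}},\\
 \tilde R(X,p,\Lambda_X(y)-X)-\tilde R(X,0,0).
\end{gather*}
By \eqref{eqR} and \eqref{eqLambda}, each of these terms is $\preceq\abs p/d$. The same bound holds after applying $\abs p\nabla_p$, $d\nabla_X$ or $T\cdot\nabla_X$. We conclude with the decomposition $V=\alpha T+O_\infty(1)$.
\end{proof}

\section{Stability of the approximate solutions}\label{secStab}

In this section $\xi$ is a smooth solution of \eqref{eqLake} which is a $\mu$-rearrangement of the functions $\xi_X$ and has energy $E=b_0L/4\pi+O(1)$. We consider centres in
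\[
 \mathcal K=\{X\in\mathcal U:\abs{H(X)-E}\le1\}.
\]
By \eqref{eqHV},
\begin{equation}\label{eqDistance}
 \log d=-L\Bigl(1-\frac{b_0}b\Bigr)+O(1)\qquad\text{on }\mathcal K,
\end{equation}
so that $\mathcal K$ is a compact subset of $\mathcal U$.

\subsection{The truncated functional}
Let $\rho=d\,L^{-2\pi K/b(X)}$. We fix $K$ so large that the bound $CL^C\abs p/d$ of lemma~\ref{lemFrame}(c) is at most $1/L$ when $\abs p\le L\rho$. Note that $1/\rho\preceq1/d$.

With $\lambda_*=2E-K\log L$, we have $\frac{b(X)}{2\pi}\log\frac\rho\eps=\lambda_*+O(1)$ on $\mathcal K$. Hence there are constants $c_1<C_1$ such that $\Psi\ge-\lambda_*$ in $B(X,c_1\rho)$ and $\Psi\le-\lambda_*-1$ in $B(X,2C_1\rho)\setminus B(X,C_1\rho)$.

Let $\vartheta$ be a smooth nondecreasing function, with first and second derivatives bounded independently of $\eps$, such that $\vartheta(s)=s$ for $s\ge-\lambda_*$ and $\vartheta$ is constant for $s\le-\lambda_*-1$. We set $\Theta=\vartheta(\Psi)$ in $B(X,2C_1\rho)$, and extend $\Theta$ to $\Omega$ by a constant. We define
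\[
 v=\xi-\xi_X,\quad w=Gv,\quad\cM=-\dual\Theta v,\quad\cN=\cM+\eps^{20},\quad\cD=\cN-\tfrac12\dual vw .
\]
We also denote by $m$ the integral of $\xi$ with respect to $\mu$ outside $\Lambda_X(B_2)$.

\begin{lemma}\label{lemLayer}
If $X\in\mathcal K$, then $\norm v_1^2+m\le C\cM$ and
\[
 \abs{\dual{V\cdot\nabla_X\Theta+\{\psi_X,\Theta\}}{v}}\le CW\cN .
\]
\end{lemma}

\begin{proof}
For $0<\lambda<\max\xi_X\le C\eps^{-2}$, the set $\{\xi_X>\lambda\}$ is of the form $\Lambda_X(B_{s_\lambda})$ with $s_\lambda\le1$, and it has the same measure as $\{\xi>\lambda\}$. Let $\Delta_\lambda$ be the symmetric difference of these two sets. For every bounded function $F$ and all constants $F_\lambda$,
\begin{equation}\label{eqLayer}
 \abs{\dual Fv}\le\iint_{\Delta_\lambda}\abs{F-F_\lambda}\du\mu\du\lambda .
\end{equation}
Let $\Theta_\lambda$ be the value of $\Theta$ on $\Lambda_X(\partial B_{s_\lambda})$. By lemma~\ref{lemFrame}(a) and (c), $\Theta-\Theta_\lambda$ is positive inside this curve and negative outside it. Therefore
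\[
 \cM=\iint_{\Delta_\lambda}\abs{\Theta-\Theta_\lambda}\du\mu\du\lambda .
\]
Moreover $\abs{\hat\Theta-\Theta_\lambda}$ is comparable to $\abs{\abs y^2-s_\lambda^2}$ on $B_3$, and $\abs{\Theta-\Theta_\lambda}\ge c(1+\abs\Theta)$ outside $\Lambda_X(B_2)$. This gives $m\le C\cM$. It also gives $\cM\ge c\,\eps^{-2}\int\mu(\Delta_\lambda)^2\du\lambda$, whence $\cM\ge c\norm v_1^2$ by the Cauchy--Schwarz inequality.

Since $\{\Psi,\Theta\}=0$, we have
\[
 F:=V\cdot\nabla_X\Theta+\{\psi_X,\Theta\}=\vartheta'(\Psi)\,(V\cdot\nabla_X+Y\cdot\nabla_x)\Psi .
\]
On $B_3$, $\hat F=V\cdot\nabla_X\hat\Psi+O(\eps^{25})$. By lemma~\ref{lemFrame}(a) and \eqref{eqSlow}, $V\cdot\nabla_X\hat\Psi$ is radial and has norm at most $CW$ in $C^2(B_3)$. It is thus a $CW$-Lipschitz function of $\abs y^2$. Let $F_\lambda$ be its value for $\abs y=s_\lambda$.

Outside $\Lambda_X(B_3)$ we write $x=X+p$ and
\[
 (V\cdot\nabla_X+Y\cdot\nabla_x)\Psi=V\cdot\nabla_X\bigl(\Psi(X+p)\bigr)+(Y-V)\cdot\nabla_x\Psi,
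\]
where the first derivative on the right is taken at fixed $p$. For $\abs p\le C_1\rho$, lemma~\ref{lemFrame}(b), (c) and the choice of $K$ bound this by $CW(1+\abs\Psi)$. Hence $\abs{F-F_\lambda}\le CW\abs{\Theta-\Theta_\lambda}+C\eps^{25}$ everywhere, and \eqref{eqLayer} concludes the proof.
\end{proof}

\subsection{Lower bound on the functional}
Let $\ell=\eps^{1-\eta/2}$. Let $P:\R^2\to\R^2$ be a cut-off of the identity at the scale $\ell$: $P(p)=p$ for $\abs p\le\ell$, $P(p)=0$ for $\abs p\ge2\ell$, and $\abs{D^kP}\le C\ell^{1-k}$ for $k\le2$. We work under the hypothesis
\begin{equation}\label{eqHyp}\tag{$\mathcal H$}
 X\in\mathcal K,\qquad\dual{P(\cdot-X)}{v}=0,\qquad\cM\le\eps^{2-\eta/2}.
\end{equation}
It implies that $\sqrt{\cN}/\ell\le C\eps^{\eta/4}$. We also have $\eps/\ell=\eps^{\eta/2}$ and $\ell/d\le\eps^{\eta/2}$. Splitting the kernel at the distance $\eps^{20}$, we see that
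\begin{equation}\label{eqLog}
 \sup G\abs f\le C\bigl(L\norm f_1+\eps^{30}\bigr)\qquad\text{if }\abs f\le C\eps^{-2}.
\end{equation}

\begin{lemma}\label{lemCoercive}
Under \eqref{eqHyp}, one has $c\,\cN\le\cD\le\cN$ and $\int_\Omega\abs{\nabla w}^2\le C\cN$.
\end{lemma}

\begin{proof}
Since $\dual vw=\int_\Omega\abs{\nabla w}^2/b\ge0$, it suffices to prove that
\begin{equation}\label{eqGap}
 \tfrac12\dual vw\le(1-c)\cM+o(\cN).
\end{equation}
The set $\{\xi>0\}$ has measure at most $\pi\eps^2$. We can thus rearrange the part of $\xi$ that lies outside $\Lambda_X(B_3)$ into the subset of $\Lambda_X(B_{5/2}\setminus B_2)$ on which $\xi$ vanishes. Call the result $\xi'$, and let $v'=\xi'-\xi_X$. This operation moves vorticity to larger values of $\Theta$, so that $\cM':=-\dual\Theta{v'}\le\cM$. Since $\norm{v-v'}_1\le2m$, lemma~\ref{lemLayer} and \eqref{eqLog} give
\[
 \dual v{Gv}=\dual{v'}{Gv'}+o(\cN).
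\]

The function $f=\eps^2\hat\xi'$ is a rearrangement of $\xi_*$ supported in $\bar B_3$. Let $I(f)=\frac12\int f\,(N*f)$. On $B_3\times B_3$,
\[
 G(\Lambda_X(y),\Lambda_X(y'))-b(X)N(y-y')-c_X\preceq\delta\bigl(1+\abs{\log\abs{y-y'}}\bigr).
\]
Since $v'$ has mean zero, it follows that $\frac12\dual{v'}{Gv'}=b(X)I(f-\xi_*)+o(\cN)$.

Following Yan and Yao \cite[lemma 2.1]{YY}, we apply the Riesz rearrangement inequality \cite[theorem 3.7]{LL} to the kernel $\log\frac1s+\frac{s^2}{72}$, which is nonincreasing on $(0,6]$. With $J=\int\abs y^2(f-\xi_*)$, we obtain
\[
 -\int\psi_*(f-\xi_*)-I(f-\xi_*)=I(\xi_*)-I(f)\ge\frac1{144\pi}\Bigl(J-\Bigl\lvert\int yf\Bigr\rvert^2\Bigr).
\]
By the layer-cake argument of lemma~\ref{lemLayer} and by lemma~\ref{lemFrame}(a), $J$ is comparable to $\cM'$, and $-b(X)\int\psi_*(f-\xi_*)=(1+o(1))\cM'$.

Finally, the orthogonality condition in \eqref{eqHyp} gives $\dual{x-X}{v'}=O(\ell m)$. By \eqref{eqLambda},
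\[
 \int yf\preceq\delta\sqrt\cN+\frac\ell\eps\,\cN,
\]
and the square of the right-hand side is at most $C\eps^\eta\cN$. This proves \eqref{eqGap}.
\end{proof}

\subsection{Evolution of the functional}

\begin{lemma}\label{lemModulation}
If \eqref{eqHyp} holds at some time, the condition $\dual{P(\cdot-X)}v=0$ determines a $C^1$ curve $X(t)$ near that time. As long as \eqref{eqHyp} holds, the vector $e=\dot X-V(X)$ satisfies $e\preceq\sqrt\cN/\ell$.
\end{lemma}

\begin{proof}
We write $P$ for $P(\cdot-X)$. The function $\dual P{\xi_X}=\int(\Lambda_X-X)\xi_*$ is $O_T(\eps)$, and $\dual{DP}\xi=\mathrm{Id}+O(m)$. The derivative of $\dual Pv$ with respect to $X$ is therefore $-\mathrm{Id}+o(1)$, and the implicit function theorem applies.

Differentiating the condition in time and using \eqref{eqApprox}, we find
\[
 (\mathrm{Id}+o(1))\,e=-\dual{DP}{v}\,V+\dual{\{G\xi,P\}}\xi-\dual{\{\psi_X,P\}}{\xi_X}+O(\eps^{30}).
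\]
The first term is $O(Wm)$. The components of the difference of the next two are $\mathcal B_Z(\xi_X)-\mathcal B_Z(\xi)$, where $Z=b^{-1}\nabla^\perp P_j$ has compact support and $\norm Z_{C^1}\le C/\ell$. By \eqref{eqRellich}, they are bounded by
\[
 C\ell^{-1}\norm{\nabla w}_{L^2}\bigl(\norm{\nabla\psi_X}_{L^2}+\norm{\nabla w}_{L^2}\bigr).
\]
We conclude by lemma~\ref{lemCoercive}, since $\norm{\nabla\psi_X}_{L^2}^2\le CL$.
\end{proof}

The next estimate is the central one. Its constant contains no power of $L$.

\begin{proposition}\label{propGronwall}
As long as \eqref{eqHyp} holds, $\abs{\dot\cD}\le CW(X)\,\cD$.
\end{proposition}

\begin{proof}
By \eqref{eqApprox},
\[
 \partial_tv=-\{\psi_X,v\}-\{w,\xi\}-\{\varrho,\xi_X\}-e\cdot\nabla_X\xi_X .
\]
Since $\{\Theta,\xi_X\}=0$, we have $\dual\Theta{\{f,\xi_X\}}=0$ for every smooth $f$. We apply this with $f=w$, $\varrho$ and $\chi_i$. Since also $\dual w{\nabla_X\xi_X}=\dual v{\nabla_X\psi_X}$, we obtain
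\begin{equation}\label{eqIdentity}
 -\dot\cD=\dual{V\cdot\nabla_X\Theta+\{\psi_X,\Theta\}}v+\mathcal B_Z(v)-e\cdot\dual{\nabla_X(\psi_X-\Theta)}v-\dual w{\{\varrho,\xi_X\}},
\end{equation}
where $Z=b^{-1}\nabla^\perp(\psi_X-\Theta)$. The first term is controlled by lemma~\ref{lemLayer}, and the last one is $O(\eps^{30})$.

\emph{The third term.} In $B(X,c_1\rho)$ we have $\Theta=\Psi$, and lemma~\ref{lemFrame}(d) applies. Outside this ball, $\nabla_X\psi_X\preceq1/d$ by lemma~\ref{lemGreen}, and hence $\nabla_X\Theta\preceq1/d$. The function
\[
 \nabla_X(\psi_X-\Theta)-\beta_0-\beta_1P(\cdot-X)
\]
is thus $\preceq\delta$ in $B(X,\ell)$ and $\preceq1/d$ elsewhere. Since $v$ is orthogonal to the constants and to $P(\cdot-X)$, lemmas~\ref{lemLayer} and~\ref{lemModulation} give
\[
 e\cdot\dual{\nabla_X(\psi_X-\Theta)}v\preceq\frac{\sqrt\cN}\ell\Bigl(\delta\sqrt\cN+\frac\cN d\Bigr)=\frac\cN d\Bigl(\frac\eps\ell+\frac{\sqrt\cN}\ell\Bigr).
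\]
This is $o(W\cN)$.

\emph{The second term.} The field $Z$ is tangent to $\partial\Omega$ and equals $Y$ in $B(X,c_1\rho)$. Outside this ball, $\psi_X$ solves the homogeneous equation, vanishes on $\partial\Omega$ and is bounded by $CL$. Schauder estimates then give $Z\preceq1/d$ and $DZ\preceq1/d^2$ on $\Omega$.

We compare $Z$ with a field that follows the shore. Let $\zeta_1$ be a cut-off at the scale $d$, supported in $B(X,c_0d)$ and equal to $1$ on $B(X,c_0d/2)$, and let
\[
 Y'=\alpha(X)T+\zeta_1\bigl(Y-\alpha(X)T\bigr).
\]
By lemmas~\ref{lemVelocity} and~\ref{lemFrame}(b), $Y-\alpha(X)T\preceq1$ in $B(X,c_0d)$. Hence $Y'$ is tangent to $\partial\Omega$ and $\norm{Y'}_{C^1}\preceq1/d$. In $B(X,c_1\rho)$ we have $Y'=Y$, so that $\abs{Y'}+\abs{DY'}\le CW$ there.

Write $v=v_1+v_2$, where $v_1$ is the restriction of $v$ to $\Lambda_X(B_2)$. Then $\norm{v_2}_1=m=-\dual{v_1}1$ and, by \eqref{eqLog},
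\[
 \int_\Omega\abs{\nabla Gv_2}^2\preceq\cN^2 .
\]
Let $x\notin B(X,c_1\rho)$. The function $\nabla_xG(x,\cdot)$ solves the homogeneous equation in $B(X,c_1\rho/2)$ and is bounded there by $C/\abs{x-X}$. By the interior gradient estimate, its oscillation on $\Lambda_X(B_2)$ is $\preceq\delta/\abs{x-X}$. Therefore
\[
 \nabla Gv_1(x)\preceq\frac{m+\delta\norm v_1}{\abs{x-X}},\qquad\int_{\Omega\setminus B(X,c_1\rho)}\abs{\nabla w}^2\preceq\delta^2\cN+\cN^2 .
\]
By \eqref{eqRellich} and lemma~\ref{lemCoercive}, we deduce that $\abs{\mathcal B_{Y'}(v)}\le CW\cN$.

The field $Z'=Z-Y'$ is tangent to $\partial\Omega$ and vanishes in $B(X,c_1\rho)$. Using \eqref{eqRellich} once more,
\[
 \mathcal B_{Z'}(v)=\dual{Z'\cdot\nabla Gv_1}{v_2}+\mathcal B_{Z'}(v_2)\preceq\frac{\cN^{3/2}}{d^2}=\frac\cN d\,\frac{\sqrt\cN}d .
\]
This is $o(W\cN)$ by \eqref{eqHyp}. Every term in \eqref{eqIdentity} is thus bounded by $CW\cN$, and lemma~\ref{lemCoercive} concludes the proof.
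\end{proof}

\section{Asymptotics of vortices}\label{secVortices}

\subsection{Vortices for the shallow water equation}

\begin{proof}[Proof of theorem~\ref{thmLake}]
\emph{The initial time.} For $\abs{X-x_0}\le\eps$, $\delta$ is comparable to $\eps$, and the derivative of $\dual{P(\cdot-X)}{\xi_\eps(0)-\xi_X}$ with respect to $X$ is $-\mathrm{Id}+o(1)$. By \eqref{eqLambda}, the value of this function at $x_0$ is $\preceq\eps^2$. It therefore vanishes at a point $X(0)$ with $X(0)-x_0\preceq\eps^2$.

For this centre, the symmetric difference of $\{\xi_\eps^\circ>\lambda\}$ and $\{\xi_X>\lambda\}$ lies in a region where $\abs y^2-s_\lambda^2\preceq\eps$. Hence $\norm v_1\preceq\eps$ and
\[
 E=H(X(0))+o(1)=b_0L/4\pi+O(1).
\]
Since $\abs\Theta\le CL$, the layer-cake formula also gives $\cM(0)\preceq\eps^2$.

Let $X(t)$ be the curve of lemma~\ref{lemModulation}, on the largest interval on which \eqref{eqHyp} holds. On this interval,
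\begin{equation}\label{eqEnergy}
 E-H(X)=\dual{\psi_X}v+\tfrac12\dual vw=o(1),\qquad\dot X=V(X)+o(1).
\end{equation}

\emph{The motion of the centre.} By \eqref{eqDistance}, every limit of points of $\mathcal K$ as $\eps\to0$ lies either on $\{b=b_0\}$ or on $\partial\Omega\cap\{b\ge b_0\}$. By continuity, $X(t)$ stays at distance $o(1)$ from $\Gamma$.

The field $\nabla^\perp b$ on the isobath arcs and the field $T$ on the shore arcs orient $\Gamma$ in the same way, since both leave $\{x\in\Omega:b(x)>b_0\}$ on their left. Choose a homeomorphism $\sigma:\Gamma\to\R/\mathbb Z$ which is smooth on each closed arc, with positive derivative for this orientation. Since the arcs meet transversally, $\sigma$ extends smoothly to a neighbourhood of $\Gamma$. By \eqref{eqHV} and \eqref{eqEnergy},
\begin{equation}\label{eqSigma}
 \frac{\mathrm d}{\mathrm dt}\sigma(X)=\frac1{4\pi}\Bigl(\log\frac d\eps\,\frac{\nabla^\perp b\cdot\nabla\sigma}b+\frac{T\cdot\nabla\sigma}d\Bigr)+o(W).
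\end{equation}
In a small fixed neighbourhood of a corner of $\Gamma$, both terms are positive, and $\log\frac d\eps\ge\eta L$. Near the rest of an isobath arc, $d$ is bounded from below and the first term dominates. Near the rest of a shore arc, $d\le\eps^c$ by \eqref{eqDistance}, and the second term dominates. The derivative \eqref{eqSigma} is therefore comparable to $W$ everywhere.

In each revolution, the centre crosses a fixed piece of isobath on which $W\le CL$. A revolution thus takes a time at least $c/L$. We conclude that
\[
 \int_0^tW(X(s))\du s\le C(1+Lt).
\]

\emph{Closing the estimates.} By proposition~\ref{propGronwall} and lemma~\ref{lemCoercive},
\[
 \cN(t)\le C\cN(0)\,e^{CLt}\preceq\eps^{2-Ct}.
\]
We choose $t_0$ such that $Ct_0\le\eta/4$. Together with \eqref{eqEnergy}, this shows that the inequalities in \eqref{eqHyp} remain strict, so that \eqref{eqHyp} holds on $[0,t_0]$. Assertion (a) follows from lemma~\ref{lemLayer} and \eqref{eqLambda}. Assertion (b) is \eqref{eqDistance}, and (c) follows from \eqref{eqHV}, \eqref{eqEnergy} and \eqref{eqSigma}.

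\emph{The limit.} We lift $\sigma$ to $\R$ and use $s=\sigma(X)$ as a parameter. Let $\tau_\eps(s)$ be the corresponding value of $Lt/4\pi$. By \eqref{eqSigma}, $\tau_\eps'$ is bounded. It converges to $b/(\nabla^\perp b\cdot\nabla\sigma)$ when $s$ corresponds to an interior point of an isobath arc, and to $0$ when $s$ corresponds to an interior point of a shore arc. By dominated convergence, $\tau_\eps(s)$ converges to the time at which $q$ reaches or jumps over the point of parameter $s$. The inverses of these increasing functions converge at every continuity point of their limit. This is the last assertion of the theorem.
\end{proof}

\subsection{Vortex rings for the Euler equation}

\begin{proof}[Proof of theorems~\ref{thmBall} and~\ref{thmWall}]
Let $\Omega'\subset\{(z,r):r>0\}$ be the meridian section of the fluid domain, let $b=r$ and $b_0=r_0$, and let $G'$ be the Green function of $\Omega'$ associated with flows of finite energy. Let $\Gamma'$ be the compact arc of the boundary of $\{r>r_0\}\cap\Omega'$ that the ring should describe, slightly extended at both ends.

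Choose a bounded smooth simply connected domain $\Omega\subset\Omega'$, at positive distance from the axis, which coincides with $\Omega'$ near $\Gamma'$. Let $\mathcal O$ be a small neighbourhood of $\Gamma'$ in $\bar\Omega$. For $x'\in\mathcal O$, the function $G'(\cdot,x')-G(\cdot,x')$ solves the homogeneous equation in $\Omega$. Its boundary values vanish near $\mathcal O$ and depend smoothly on $x'$ on the rest of $\partial\Omega$. Hence $G'-G$ is smooth on $\mathcal O\times\mathcal O$, and lemma~\ref{lemGreen} holds there for $G'$. The construction of section~\ref{secApprox} is local, and so it applies to $G'$ for $X$ near $\Gamma'$.

Let $\xi$ be the solution with initial datum $\xi_{X(0)}$, where $X(0)=(z_0,r_0)$, so that $\cM(0)=0$. By the classical theory \cite{UY}, it exists and is smooth as long as its support stays in $\mathcal O$. We add to \eqref{eqHyp} the hypothesis
\begin{equation}\label{eqSupport}
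 \supp\xi(t)\subset\Lambda_{X(t)}(B_2).
\end{equation}
Then $m=0$, $v_2=0$ and $\mathcal B_{Z'}(v)=0$. The arguments of section~\ref{secStab} now involve $G'$ only on $\mathcal O\times\mathcal O$, and the integral of $\abs{\nabla w}^2$ only over $\mathcal O$, provided that we multiply $Y'$ by a fixed cut-off supported in $\mathcal O$ and equal to $1$ near $\Gamma'$. This changes neither its tangency nor its bounds, and \eqref{eqRellich} holds in $\Omega'$ for such fields. Proposition~\ref{propGronwall} and \eqref{eqEnergy} thus remain valid.

As in the previous proof, the parameter $\sigma(X)$ along $\Gamma'$ increases at a rate comparable to $W$. Hence $\int W\du t\le C$ until the centre reaches the end of the arc, and $\cN\le C\eps^{20}$. It follows that $e\preceq\eps^9$ and that, near the core,
\[
 \abs{\nabla w}\le C\bigl(\norm v_1\sup\abs v\bigr)^{1/2}\le C\eps^4 .
\]

It remains to propagate \eqref{eqSupport}. Write the position of a fluid particle as $\Lambda_{X(t)}(y(t))$. While $\abs y\le2$,
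\[
 D\Lambda_X\,\dot y=\bigl(b^{-1}\nabla^\perp(\Psi+\varrho+w)\bigr)\circ\Lambda_X-e\cdot\nabla_X\Lambda_X .
\]
Since $\hat\Psi$ is radial, the term in $\Psi$ does not change $\abs y$, and the other terms change it at a rate $O(\eps^3)$. The time interval has length $O(1/L)$, so the support stays in $\Lambda_X(B_{3/2})$. All the hypotheses therefore persist along the whole arc.

The laws for the distance and for the speed follow from \eqref{eqDistance} and \eqref{eqHV}. The limit is identified as in the proof of theorem~\ref{thmLake}, with $\nabla^\perp\log b=(1/r,0)$. For the ball, the shore arc joins $(-a_0,r_0)$ to $(a_0,r_0)$ through the equator $r=1$. For the wall, it starts at $(0,r_0)$ and contains $(0,r_1)$.
\end{proof}

\end{document}
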